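\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title{Dynamical $\Phi^4$ Limits of Ising--Kac Models with Diffusion-Based Interactions in Every Spectral Dimension Below Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
H.~Chen and S.~Yang derived the dynamical $\Phi^4$ equation from an Ising model with heat-kernel interaction on the Sierpi\'nski gasket, where no renormalization is needed. We extend this correspondence to the whole subcritical range of spectral dimensions, $d_s<4$. We assume only an on-diagonal bound for the discrete heat kernels and their convergence in $L^2$. After an explicit local correction of the temperature, the Gibbs measures converge to a non-Gaussian measure. The Glauber dynamics, started from equilibrium or from laws with uniformly integrable densities, converge to the associated gradient diffusion. The limit does not depend on the approximating graphs, and it is also the limit of renormalized lattice $\Phi^4$ equations. For $d_s<2$ there is no correction and every integrable initial profile is allowed.
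\end{abstract}

\tableofcontents

\section{Introduction}

Near criticality, the Glauber dynamics of an Ising--Kac model should be described by the equation
\begin{equation}\label{eq:phi4}
\partial_t\Phi=L\Phi+A\Phi-\tfrac13\Phi^3+\sqrt{2/\theta}\,\xi ,
\end{equation}
where $\xi$ is space--time white noise. Chen and Yang \cite{CY} proposed the heat kernel of $L$ as the Kac interaction on spaces without translations, and proved this statement on the Sierpi\'nski gasket. The gasket has spectral dimension $d_s\approx1.37$, and their proof relies on the continuity of the solution, which requires $d_s<2$. Power counting predicts a nonlinear limit for all $d_s<4$; see \cite[Remark~1]{CY}. The number of divergent counterterms, however, grows without bound as $d_s\uparrow4$, and the Taylor expansions normally used to remove them do not exist on a fractal.

We prove the correspondence for all $d_s<4$ (Theorem~\ref{thm:main}) by constructing the limit directly from the spin system. We first renormalize perturbation theory to every order, with a resolvent estimate in place of Taylor expansion. Correlation inequalities then show that the truncated series approximates the true magnetization, which leads to convergence of the Gibbs measures. Finally, an asymptotically sharp susceptibility bound turns this into convergence of the dynamics.

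\paragraph{Organization of the paper.}
The model, the results and the literature occupy the rest of this section. Section~\ref{sec:pert} constructs the counterterms, and Section~\ref{sec:susc} bounds the susceptibility. Sections~\ref{sec:gibbs} and~\ref{sec:dyn} prove the static and dynamic parts of Theorem~\ref{thm:main}. Section~\ref{sec:last} proves Theorems~\ref{thm:lattice} and~\ref{thm:profile}.

\subsection{Heat kernel Kac interaction with a local temperature}

Let $(K,m)$ be a standard probability space without atoms. The notation $\ip\cdot\cdot$ and $\|\cdot\|_p$ refers to $m$. Let $P_t=e^{tL}$ be a strongly continuous, conservative, symmetric Markov semigroup on $L^2(m)$ with density $p_t$.

Let $V_N$ be a set of $n=n_N\to\infty$ sites, identified with the cells of a partition of $K$ into sets of mass $1/n$. Functions and kernels on $V_N$ are thus step functions on $K$. Kernels are always densities with respect to $m$, so an operator on $V_N$ acts on $L^2(m)$ by first averaging over cells. Let $(P^N_t)_{t>0}$ be a conservative symmetric Markov semigroup on $V_N$ with kernel $p_t^N$. It need not tend to the identity as $t\downarrow0$. We fix $0<d<4$ and assume:
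\begin{itemize}
\item[(H1)] $p_t^N(x,y)\le C(1+t^{-d/2})$ for all $N,t,x,y$;
\item[(H2)] $p^N_t\to p_t$ in $L^2(m\otimes m)$ for every $t>0$.
\end{itemize}

Discrete tori of dimension $d\le 3$ satisfy these hypotheses. So does the gasket $SG$, with $d=d_{SG}=2\log3/\log5$, by the diagonal bound and the uniform kernel convergence in \cite[Section~2.2]{CY}. Here the cells are chosen so that the map from a point to its vertex tends to the identity in measure, which is possible because the vertex measures converge weakly to $m$. The hypotheses pass to Cartesian products, with the exponents adding. This covers $SG^2$, $SG\times\mathbb T^2$ and $SG^2\times\mathbb T$, for which $d\approx2.73$, $3.37$ and $3.73$. They also pass to the subordinated generator $-(-L)^\alpha$, with exponent $d/\alpha$. Hence every $d\in[d_{SG},4)$ occurs on the gasket itself.

As in \cite{CY}, the heat time $\eta=\eta_N$ and the inverse temperature $\beta=1+a\eta$, $a=a_N$, satisfy
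\begin{equation}\label{eq:scaling}
\lambda:=\frac1{n\eta^2}\longrightarrow\frac1\theta\in(0,\infty),\qquad a\longrightarrow A\in\R .
\end{equation}
Put $\delta=2-d/2$ and $i_*=\lfloor1/\delta\rfloor$. The couplings are
\[
J(x,y)=\frac\beta n\,b(x)b(y)\,p^N_\eta(x,y),\qquad b=(1-\eta r)^{-1/2},\qquad r=\sum_{i=1}^{i_*}\lambda^ir_i .
\]
The functions $r_i$ on $V_N$ depend only on $\eta$ and $P^N_\eta$. They are defined by the finite recursion ending in \eqref{eq:counter}, and $b\to1$ uniformly. For $d<2$ we have $r=0$, which is the model of \cite{CY}. For $2\le d<3$ the only term is the Wick counterterm
\begin{equation}\label{eq:wick}
r_1(x)=\eta\sum_{k\ge1}(1-\eta)^kp^N_{k\eta}(x,x).
\end{equation}
On a vertex-transitive graph, $r$ is constant and only shifts $\beta$.

Let $\mu_N\propto\exp(\frac12\sum_{x\ne y}J(x,y)\sigma(x)\sigma(y))$ be the Gibbs measure on $\{-1,1\}^{V_N}$. In the Glauber dynamics $(\sigma_t)$, the spin at $x$ flips at rate $\frac12[1-\sigma(x)\tanh\sum_{y\ne x}J(x,y)\sigma(y)]$. The rescaled magnetization is
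\[
\X^N_t(f)=\eta^{-1/2}\ip{\sigma_{t/\eta}}f .
\]

\subsection{Main results}

Fix an orthonormal basis of $L^2(m)$ consisting of bounded functions, and identify a field $\Phi$ with its coordinates in $\R^{\mathbb N}$. For the laws below, $\Phi(f)$ extends to all $f\in L^2(m)$ by continuity in probability. Let $\mathcal C$ be the algebra of functions $F=g(\Phi(f_1),\dots,\Phi(f_k))$, where the $f_i$ are bounded and $g$ is smooth and bounded with all its derivatives. Set $\nabla F=\sum_i(\partial_ig)f_i$.

We write $\X^N\Rightarrow\Phi$ if $(\X^N(f^N_i))_{i\le k}$ converges in law to $(\Phi(f_i))_{i\le k}$ whenever the $f_i^N$ are uniformly bounded and tend to $f_i$ in $L^2(m)$. For processes, the convergence is in $D(\R_+;\R^k)$.

\subsubsection{The subcritical range}

\begin{theorem}[Dynamical $\Phi^4$ limit for $d<4$]\label{thm:main}
Assume \textup{(H1)}, \textup{(H2)} and \eqref{eq:scaling}.
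\begin{enumerate}
\item[(i)] Under $\mu_N$, the field $\X_0^N$ converges to a field with a non-Gaussian law $\mu$. This law depends only on $L,\theta,A$ and $i_*$.
\item[(ii)] The form $\mathcal E(F)=\theta^{-1}\int\|\nabla F\|_2^2\,d\mu$, $F\in\mathcal C$, is closable in $L^2(\mu)$. Its closure is the Dirichlet form of a $\mu$-reversible Markov process $\Phi$ with continuous paths.
\item[(iii)] Suppose that the laws of $\sigma_0$ have uniformly integrable densities with respect to $\mu_N$, and that $\X^N_0$ converges in law. Then $\X^N\Rightarrow\Phi$, started from the limiting law.
\end{enumerate}
\end{theorem}

Part (iii) covers the stationary dynamics. By Lemma~\ref{lem:quench}, it also covers a quench from equilibrium at any other value of $A$ and in any bounded rescaled external field.

For $d\ge2$, equation \eqref{eq:phi4} is understood through renormalized approximations; see \cite{HM} for lattice approximations on $\mathbb T^3$. The next result shows that $\Phi$ is the dynamical $\Phi^4$ model in this sense.

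\begin{theorem}[Identification of the limit]\label{thm:lattice}
Assume also that $P^N_t=e^{tL_N}$. There are functions $\bar r_N$ on $V_N$, independent of $A$, such that the stationary solutions of
\begin{equation}\label{eq:lattice}
d\Phi^N=\bigl[L_N\Phi^N+(A+\bar r_N)\Phi^N-\tfrac13(\Phi^N)^3\bigr]dt+\sqrt{2n/\theta}\,dw
\end{equation}
converge to the stationary process $\Phi$. Here $(w(x))_{x\in V_N}$ are independent standard Brownian motions. One has $\bar r_N=0$ for $d<2$, and $\bar r_N(x)=\theta^{-1}(1-L_N)^{-1}(x,x)$ for $2\le d<3$.
\end{theorem}

\begin{remark}[The range of dimensions is optimal]
Suppose that $\max_xp^N_\eta(x,x)\ge c\eta^{-2}$, as in spectral dimension at least four. The Kac condition $\max_{x,y} p^N_\eta(x,y)/n\to0$ then forces $\lambda\to0$, so \eqref{eq:scaling} is impossible. Moreover, let $\phi=\sqrt{n\eta}\,\sigma$ and $\chi=\max_x\mu_N[\phi(x)\ip\phi1]$. The tree diagram bound \cite{Aiz} shows that the fourth cumulant of $\ip\phi f$ has modulus at most $2\lambda\chi^4\|f\|_\infty^4$. As in \cite{Aiz}, every limit with bounded $\chi$ is therefore Gaussian.
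\end{remark}

\subsubsection{Arbitrary initial profiles below dimension two}

\begin{theorem}\label{thm:profile}
Assume \textup{(H1)}, \textup{(H2)} and \eqref{eq:scaling} with $d<2$. Let $\Phi_0\in L^1(m)$, and suppose that $\|\eta^{-1/2}P^N_\eta\sigma_0-\Phi_0\|_1\to0$ in probability. Then $f\mapsto\X^N(P^N_\eta f)$ converges to a continuous process whose law depends only on $L,\theta,A,\Phi_0$. This process is a limit of processes from Theorem~\ref{thm:main} whose initial laws concentrate at $\Phi_0$.
\end{theorem}

On the gasket, $|\X^N_t(\varphi-P^N_\eta\varphi)|\le\sqrt\eta\,\|L\varphi\|_\infty$ for the test functions used in \cite{CY}. Thus Theorem~\ref{thm:profile} contains the convergence in \cite[Theorem~3]{CY}. For continuous $\Phi_0$, that theorem identifies the limit as the mild solution of \eqref{eq:phi4}.

For $2\le d<4$ we do not treat deterministic initial profiles, and we construct $\Phi$ in law rather than as a function of the noise.

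\subsection{Relation to previous work}

On Euclidean lattices, the dynamical limit is known in dimensions one \cite{BPRS,FR}, two \cite{MW} and three \cite{GMW}. These results allow deterministic initial profiles. The Gibbs measures were shown to converge in dimension two in \cite{HI}. To our knowledge, \cite{CY} is the only earlier Ising--Kac limit of this kind on a fractal.

The renormalized equation on rough spaces was studied by H.~Chen and Y.~Yang \cite{CYw}. They assume two-sided sub-Gaussian bounds and a condition on the H\"older exponent of the heat kernel. They obtain local solutions for $d_s<14/5$, and global solutions and invariant measures for $d_s<8/3$. They note that $SG^2$ lies outside their conditions. The full subcritical range has been reached for the fractional Laplacian in Euclidean space \cite{DGR,EW}, without a derivation from a spin system.

Several of our tools are borrowed. Inductive renormalization by a flow equation is due to Polchinski \cite{Pol}. Truncated flows are used nonperturbatively in \cite{DGR} and, with forward--backward equations, in \cite{GM}. Bauerschmidt and Dagallier \cite{BD} combined the flow in the temperature with the inequality of Ding, Song and Sun \cite{DSS} to deduce log-Sobolev inequalities from susceptibility bounds. Lemma~\ref{lem:grad} is a form of their gradient estimate that keeps the sharp constant. See \cite{BBD} for this method and its relation to Eldan's stochastic localization. Section~\ref{sec:dyn} follows the scheme of Mosco convergence on varying spaces \cite{KS}. The passage from measures to gradient diffusions is known for log-concave measures \cite{ASZ}, and the form for $\Phi^4_3$ was constructed from the SPDE in \cite{ZZ}.

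\section{Renormalized perturbation theory}\label{sec:pert}

Throughout, $\eta$ is sufficiently small. The estimates in Sections~\ref{sec:pert} and~\ref{sec:susc} use only (H1) and bounds on $\lambda^{\pm1}$ and $a$. We write $X\preceq t^\alpha$ if $X\le C_\kappa t^{\alpha+\kappa}$ for every $\kappa>0$, uniformly in $N$ and $1\le t\le1/\eta$.

\subsection{The flow in the temperature}

Write $P=P^N_\eta$, $P^{1/2}=P^N_{\eta/2}$, $\Lambda=1/\eta$ and
\[
\phi=\sqrt{n\eta}\,b\sigma,\qquad\phi(f)=\ip\phi f,\qquad\text{so that}\quad\X^N(f)=\sqrt\lambda\,\phi(f/b).
\]
From now on $\mu$ and $\mathcal E$ are written in the variable $\phi=\sqrt\theta\,\Phi$, which removes the factor $\theta^{-1}$ from $\mathcal E$. For $t\le\Lambda$ and $h:V_N\to\R$, define probability measures
\[
\mu_{t,h}(\sigma)=\exp\Bigl(\frac{\Lambda-t}2\ip\phi{P\phi}+\ip h\phi-W_t(h)\Bigr).
\]
Here $t$ is a squared mass, not the time of the dynamics. We have $\mu_N=\mu_{-a,0}$, and $\mu_{\Lambda,h}$ is a product measure. With gradients taken in $L^2(m)$, the mean of $\phi$ is $M_t=\nabla W_t$ and its covariance is $\nabla M_t$. Setting $\Delta_P=\Tr(P\nabla^2)$, direct differentiation gives
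\begin{gather}
\partial_tW+\tfrac12\Delta_PW+\tfrac12\ip{\nabla W}{P\nabla W}=0,\qquad
\partial_tM+\tfrac12\Delta_PM+\nabla M\,PM=0,\label{eq:pol}\\
W_\Lambda(h)=\frac1{\lambda\eta^2}\int\log\cosh\bigl(\sqrt{\lambda\eta}\,\eta bh\bigr)\,dm+\text{const}.\label{eq:terminal}
\end{gather}

We solve \eqref{eq:pol}--\eqref{eq:terminal} modulo constants as a formal power series in $\lambda$, keeping $V_N$, $\eta$ and the $r_i$ fixed. A superscript $i$ on $W,M,S,\Theta,D$ denotes the coefficient of $\lambda^i$. For $1\le t\le\Lambda$ put
\[
\mathcal A=\frac{I-P}\eta,\qquad G_t=(\mathcal A+tP)^{-1}=\bigl(t+(1-t\eta)\mathcal A\bigr)^{-1}=\eta\sum_{k\ge0}(1-t\eta)^kP^k .
\]
We write the series as $\frac12\ip h{S_th}-\Gamma_t(S_th)$, where $\Gamma_t(y)$ has only terms of even degree at least four. Substitution shows that \eqref{eq:pol}--\eqref{eq:terminal} hold if, with $D=SPS$,
\begin{gather}
\partial_t\Gamma+\tfrac12\ip y{\Theta y}=-\tfrac12\Tr(D\nabla^2\Gamma)+\tfrac12\ip{\nabla\Gamma}{D\nabla\Gamma}+\ip{\nabla\Gamma}{S\Theta y},\label{eq:Gamma}\\
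S_t^{-1}=G_t^{-1}-r-\int_t^\Lambda\Theta_s\,ds,\qquad
\Gamma_\Lambda(y)=\sum_{j\ge2}c_j\lambda^{j-1}\eta^{j-2}\int(1-\eta r)^jy^{2j}\,dm.\label{eq:S}
\end{gather}
Here $z^2/2-\log\cosh z=\sum c_jz^{2j}$, so $c_2=1/12$. The quadratic part of \eqref{eq:Gamma} defines the symmetric kernel $\Theta_t$.

Let $\Gamma^{i,j}$, $2\le j\le i+1$, be the symmetric kernel of the part of $\Gamma$ of order $\lambda^i$ and degree $2j$. The system is triangular. Given all lower orders, it determines $\Gamma^{i,i+1},\dots,\Gamma^{i,2}$ in turn, and then $\Theta^i$. We define
\begin{equation}\label{eq:counter}
r_i=-\int_1^\Lambda\Theta^i_s1\,ds\quad(i\le i_*),\qquad r_i=0\quad(i>i_*),
\end{equation}
and \eqref{eq:S} then gives $S^i$. For instance, $S^0=G$, the first-order part of $\Gamma$ is $\frac1{12}\int y^4dm$, and $\Theta^1_t$ is multiplication by $-(G_tPG_t)(x,x)$. This gives \eqref{eq:wick}.

\subsection{Kernel norms and a resolvent estimate}

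Let $Q(f)=\ip f{(\mathcal A+I)f}$. For a kernel $U(x_1,\dots,x_k)$, let $[U]_0$ be the largest integral of $|U|$ over all variables but one. For $t\ge1$, let $[U]_t$ be the least $c\ge[U]_0$ such that
\[
t\int|U|\,\bigl(f(x_i)-f(x_j)\bigr)^2dm^{\otimes k}\le c\,Q(f)\qquad\text{for all }i,j\text{ and }f:V_N\to\R .
\]
This norm expresses locality at heat time $1/t$ without using a metric. The following rules are immediate from the definition.
\begin{itemize}
\item If $1\le t\le s$, then $[U]_t\le[U]_s\le4s[U]_0$. For $t\le\Lambda$ we have $[P]_t\le2$. For kernels supported on the diagonal, $[U]_t=[U]_0$.
\item Joining $U$ and $U'$ by integrating over one shared variable gives a kernel of norm at most $4[U]_t[U']_t$.
\item Integrating two variables of $U$ against a kernel $D$ gives a kernel of norm at most $\|D\|_\infty[U]_t$. We call this a loop.
\end{itemize}
By (H1), $\|P^N_u\|_{2\to\infty}\le C(1+u^{-d/4})$. Since $d<4$, summing the series for $G_t$ yields
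\begin{equation}\label{eq:G}
\|G_tP^{1/2}\|_{2\to\infty}\le Ct^{-\delta/2},\qquad\|G_t\|_{2\to\infty}\le\eta\sqrt n+C\le C' .
\end{equation}

For a symmetric two-point kernel $U$, let $U^\circ f=(U1)f-Uf$. The next lemma shows that subtracting the local part of a kernel at scale $s$ gains almost a factor $t/s$. In Euclidean space this gain comes from Taylor's formula.

\begin{lemma}\label{lem:chain}
We have $[G_t]_t\le C/t$. If $U_1,\dots,U_k$ are symmetric, $1\le t\le s_1,\dots,s_k\le\Lambda$, $s=\max_ls_l$ and $\kappa>0$, then
\[
\Bigl[\sum_{\pi}G_tU^\circ_{\pi(1)}G_t\cdots U^\circ_{\pi(k)}G_t\Bigr]_t\le C_{k,\kappa}\,\frac{s^\kappa}t\prod_{l=1}^k\frac{[U_l]_{s_l}}{s_l},
\]
where the sum runs over all permutations.
\end{lemma}

\begin{proof}
By multilinearity, assume that $U_l\ge0$ entrywise and $[U_l]_{s_l}\le s_l$. By polarization, it suffices to bound $G_t(U^\circ G_t)^k$ when $U$ is a sum of some of the $U_l$. Then $[U]_0\le ks$. Since $G_t^{-1}\ge\mathcal A$ and $G_t^{-1}\ge I$ as forms,
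\begin{equation}\label{eq:formbound}
0\le\ip f{U^\circ f}\le\tfrac k2Q(f)\le k\ip f{G_t^{-1}f}.
\end{equation}
For $0\le z\le1$ let $R=R(z)=(G_t^{-1}+zU^\circ)^{-1}$. The operator $\mathcal B=(1-t\eta)\mathcal A+zU^\circ$ is the negative of a symmetric Markov generator, so $tR=t(t+\mathcal B)^{-1}$ is a Markov kernel. Moreover,
\[
t\iint R(x,y)\bigl(f(x)-f(y)\bigr)^2dm^{\otimes2}=2\ip f{(I-tR)f}\le\frac2t\ip f{\mathcal Bf}\le\frac CtQ(f).
\]
Hence $[R(z)]_t\le C/t$ on $[0,1]$, which includes the first assertion.

Next consider the derivatives $R^{(q)}=(-1)^qq!\,R(U^\circ R)^q$. The identity $R=G_t-zG_tU^\circ R$ and \eqref{eq:G} give $\|R\|_{2\to\infty}\le Cs$. By \eqref{eq:formbound}, $\|R^{1/2}U^\circ R^{1/2}\|_{2\to2}\le k$. Therefore
\[
[R^{(q)}]_t\le4t\,q!\,\|R\|_{2\to\infty}\|U^\circ\|_{2\to2}\|R(U^\circ R)^{q-1}\|_{2\to2}\le C_qs^3,
\]
with a power of $s$ that does not depend on $q$. It follows that the Taylor polynomial of $R$ at $0$ of degree $q-1$ has norm at most $C_q/t$ on $[0,s^{-4/q}]$. By Lagrange interpolation on this interval, its $k$th coefficient has norm at most $C_qs^{4k/q}/t$. Choose $q>\max(k,4k/\kappa)$.
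\end{proof}

\subsection{Bounds and convergence of the coefficients}

\begin{proposition}\label{prop:pert}
At each order $i$, we have $\|\eta r_i\|_\infty\preceq\Lambda^{-i\delta}$ and
\begin{gather*}
[\Gamma^{i,j}_t]_t\preceq t^{2-j-(i+1-j)\delta},\qquad[\Theta^i_t]_t\preceq t^{-i\delta},\\
[S^i_t]_t\preceq t^{-1-i\delta},\qquad\|S^i_tP^{1/2}\|_{2\to\infty}\preceq t^{-\delta/2-i\delta}.
\end{gather*}
\end{proposition}

\begin{proof}
The bounds on $S^0=G$ are known. Assume all bounds at orders $l<i$. Since $D=(SP^{1/2})(SP^{1/2})^*$, they give $\|D^l_t\|_\infty\preceq t^{-\delta-l\delta}$ and $[D^l_t]_t\preceq t^{-2-l\delta}$.

Put $\omega=2-j-(i+1-j)\delta$ and argue downwards in $j$. The kernel $\Gamma^{1,2}$ is diagonal and independent of $t$. In all other cases $\omega<0$. By \eqref{eq:S}, $[\Gamma^{i,j}_\Lambda]_\Lambda\preceq\Lambda^\omega$. By the rules above, each of the three terms on the right of \eqref{eq:Gamma} contributes $\preceq s^{\omega-1}$ to $[\partial_s\Gamma^{i,j}_s]_s$. Integration over $[t,\Lambda]$ proves the bound on $\Gamma^{i,j}$. The loop rule then bounds $\Theta^i$, and \eqref{eq:counter} bounds $r_i$.

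Now write $S_t^{-1}=G_t^{-1}+\int_t^\Lambda\Theta_s^\circ\,ds+v_t$. By \eqref{eq:counter}, the multiplication operator $v_t$ has coefficients
\[
v^l_t=\int_1^t\Theta^l_s1\,ds\quad(l\delta\le1),\qquad v^l_t=-\int_t^\Lambda\Theta^l_s1\,ds\quad(l\delta>1).
\]
In both cases $\|v^l_t\|_\infty\preceq t^{1-l\delta}$ for $l\le i$. As formal series,
\begin{equation}\label{eq:neumann}
S_t=\sum_{k\ge0}\bar G_t(-v_t\bar G_t)^k,\qquad
\bar G_t=\sum_{k\ge0}(-1)^k\int_{[t,\Lambda]^k}G_t\Theta^\circ_{s_1}G_t\cdots\Theta^\circ_{s_k}G_t\,ds .
\end{equation}
The last integrand may be symmetrized. Lemma~\ref{lem:chain} then bounds the factor belonging to $\Theta^l_s$ by $Cs^{\kappa-1-l\delta}$, which is integrable at infinity. So the coefficient of $\lambda^l$ in $\bar G_t$ has norm $\preceq t^{-1-l\delta}$ for $l\le i$, and the bound on $[S^i_t]_t$ follows.

Finally, $\partial_tS=-S(P+\Theta)S$. With the convention $\Theta^0=P$ in this formula only,
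\begin{equation}\label{eq:bubble}
S^i_tP^{1/2}=S^i_\Lambda P^{1/2}+\sum_{i_1+i_2+i_3=i}\int_t^\Lambda S^{i_1}_s\Theta^{i_2}_sS^{i_3}_sP^{1/2}\,ds .
\end{equation}
The first term has $2\to\infty$ norm $\preceq\Lambda^{-1-i\delta+d/4}=\Lambda^{-\delta/2-i\delta}$. If $i_3<i$, bound the integrand by $[S^{i_1}_s]_0[\Theta^{i_2}_s]_0\|S^{i_3}_sP^{1/2}\|_{2\to\infty}$. If $i_3=i$, bound it by $\|G_sP^{1/2}\|_{2\to\infty}[S^i_s]_0$. Both are $\preceq s^{-1-\delta/2-i\delta}$, which closes the induction.
\end{proof}

\begin{lemma}\label{lem:coeff}
Let $t_N\to t>1$ and let $\xi$ be a white noise on $(K,m)$. For each $i$, the field $M^i_{t_N}(P^{1/2}\xi)$ converges in $L^2(\mathbb P\otimes m)$. Also $P^{1/2}\to I$ and $G_{t_N}\to(t-L)^{-1}$ strongly.
\end{lemma}

\begin{proof}
If $u_N\to u>0$, then (H2) and the spectral theorem give $P^N_{u_N}\to P_u$ in Hilbert--Schmidt (HS) norm. If $u_N\to0$, then $P^N_v\le P^N_{u_N}\le I$ as forms for each $v>0$ and large $N$, so $P^N_{u_N}\to I$ strongly. Dominated convergence in the series for $G$ shows that $G_{t_N}\to(t-L)^{-1}$ strongly and that $G_{t_N}P^{1/2}$ converges in HS norm.

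Call a sequence of kernels $U_N$ \emph{convergent} if $[U_N]_0$ is bounded and the integrals of $U_N$ against fixed bounded functions, in all variables but any one, converge in $L^1(m)$. The inequality
\begin{equation}\label{eq:L1}
\|U(\cdot,f_2,\dots,f_k)\|_1\le[U]_0\|f_2\|_1\prod_{l\ge3}\|f_l\|_\infty
\end{equation}
allows the functions to vary along bounded $L^1$-convergent sequences. Hence joining preserves convergence.

Loops preserve it as well, provided that $D=EE'^*$ where $E,E'$ are bounded from $L^2$ to $L^\infty$ and converge in HS norm. Indeed, $D(z,z')=\ip{E(z,\cdot)}{E'(z',\cdot)}$. Replace these two $L^2$-valued functions by fixed simple functions with the same bounds, close to their limits. As in \eqref{eq:L1}, the error is small for all large $N$. What remains is a finite sum of integrals of $U_N$ against fixed bounded functions.

We now repeat the induction of Proposition~\ref{prop:pert}, whose bounds justify dominated convergence in every scale integral. The terminal values $\Gamma^{i,j}_\Lambda$ tend to zero, except $\Gamma^{1,2}$, which is convergent. By \eqref{eq:Gamma} and \eqref{eq:neumann}, the kernels $\Gamma^{i,j}$, $\Theta^i$, $v^i$ and $S^i$ are convergent. In \eqref{eq:bubble}, the first term tends to zero. Each integrand is a product of one HS-convergent factor and strongly convergent symmetric factors. So $S^iP^{1/2}$ converges in HS norm, and the induction closes.

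The Gaussian fields $S^lP^{1/2}\xi$ therefore converge in $L^2(\mathbb P\otimes m)$ and are bounded in every $L^q(\mathbb P\otimes m)$. The field $M^i(P^{1/2}\xi)$ is a finite sum of convergent kernels integrated against them. Truncating them at a large level causes a uniformly small error, by H\"older's inequality. For the truncated fields, \eqref{eq:L1} gives convergence.
\end{proof}

\section{Bounds on the susceptibility}\label{sec:susc}

We use three results on finite ferromagnetic Ising models. By Griffiths' inequalities \cite{Gri}, zero-field expectations of products of spins are nonnegative and increase with the couplings. By the GHS inequality \cite{GHS}, third cumulants of spins are nonpositive in a nonnegative field. By the FKG inequality and \cite[Corollary~1.3]{DSS}, in every real external field
\begin{equation}\label{eq:DSS}
0\le\nabla M_t(h)(x,y)\le\nabla M_t(0)(x,y).
\end{equation}
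Thus the susceptibility $\chi_t=\|\nabla M_t(0)1\|_\infty$ bounds the norm of $\nabla M_t(h)$ on every $L^p(m)$.

Fix $\eps=\frac12\min(\delta,1)$, $\gamma=(1-\eps)/2$ and an integer $k_*\ge4/\eps$. Set
\[
\widetilde M_t(h)=\sum_{i=0}^{k_*}\lambda^iM^i_t(h)=G_th+u_t(h).
\]
For a random function $X$, let $\|X\|_{(q)}=\sup_x(\E|X(x)|^q)^{1/q}$. We write $X\preceq t^\alpha$ if $\|X\|_{(q)}\preceq t^\alpha$ for every $q$. A random field $h$ is \emph{$t$-moderate} if
\[
h=g+P^{1/2}\xi,\qquad g\preceq t^{1+\gamma},\qquad\|\ip\xi f\|_{L^q(\mathbb P)}\le C_q\sqrt t\,\|f\|_2\quad\text{for all }q,f .
\]
No independence is required. For such $h$, Proposition~\ref{prop:pert} gives $S^l_th\preceq t^{\gamma-l\delta}$. The formal series for $M$ is $Sh-S\nabla\Gamma(Sh)$. By H\"older's inequality, its part of order $i$ and degree $2j-1$ is $\preceq t^{\gamma-(j-1)\eps-(i+1-j)\delta}$. Differentiation in a direction $v$ replaces one factor $S^l_th$ by $S^l_tv$. Consequently
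\begin{equation}\label{eq:Mi}
M^i_t(h)\preceq t^{\gamma-i\eps},\qquad\|\nabla M^i_t(h)v\|_{(q)}\preceq t^{-1-i\eps}\|v\|_{(2q)} .
\end{equation}
For a constant $0\le y\le2t^\gamma$, the same count and $G_t1=1/t$ give, uniformly on $V_N$,
\begin{equation}\label{eq:const}
\widetilde M_t(ty)=y\Bigl(1-\frac{\lambda y^2}{3t}+O(t^{-3\eps/2})\Bigr).
\end{equation}

\begin{proposition}\label{prop:stab}
Suppose that $1\le t\le\Lambda$ and $\chi_s\le2/s$ on $[t,\Lambda]$. If $h$ is $t$-moderate, then $\|M_t(h)-\widetilde M_t(h)\|_{(q)}\le C_qt^{-3}$, with $C_q$ independent of $t$ and $N$.
\end{proposition}

\begin{proof}
Let $\hat u_s$ be $u_s$ truncated pointwise to $[-s^\gamma,s^\gamma]$. Let $B$ be a cylindrical Brownian motion on $L^2(m)$ independent of $h$, and solve
\begin{equation}\label{eq:approx}
d\tilde h_s=P\bigl(G_s\tilde h_s+\hat u_s(\tilde h_s)\bigr)ds+P^{1/2}dB_s,\qquad\tilde h_t=h .
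\end{equation}
The drift is locally Lipschitz with linear growth, so all moments are finite. Since $\partial_sG=-GPG$,
\[
d(G_s\tilde h_s)=G_sP\hat u_s\,ds+G_sP^{1/2}dB_s .
\]
Here the drift is bounded by $s^{\gamma-1}$. By \eqref{eq:G}, the stochastic integral has pointwise variance at most $Cs^{2\gamma}$. Hence $G_s\tilde h_s\preceq s^\gamma$, and integrating \eqref{eq:approx} shows that $\tilde h_s$ is $s$-moderate. By \eqref{eq:Mi}, $u_s(\tilde h_s)\preceq s^{\gamma-\eps}$. As $|u-\hat u|\le|u|(|u|/s^\gamma)^k$ for every $k$, the field $(u_s-\hat u_s)(\tilde h_s)$ is $\preceq$ every negative power of $s$.

The polynomial $\widetilde M$ solves the second equation in \eqref{eq:pol} with right-hand side
\[
\mathcal R=\sum_{i,j\le k_*,\ i+j>k_*}\lambda^{i+j}\nabla M^i\,PM^j .
\]
By It\^o's formula, $e_s=(M_s-\widetilde M_s)(\tilde h_s)$ satisfies
\[
de_s=-\nabla M_s\,Pe_s\,ds+\bigl[(\nabla M_s-\nabla\widetilde M_s)P(\hat u_s-u_s)-\mathcal R_s\bigr]ds+d(\text{martingale}).
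\]
By \eqref{eq:DSS} and \eqref{eq:Mi}, the bracket has norm at most $C_qs^{-4}$. Taking conditional expectations and using \eqref{eq:DSS} again,
\begin{equation}\label{eq:back}
\|e_s\|_{(q)}\le\|e_\Lambda\|_{(q)}+\int_s^\Lambda\Bigl(\frac2v\|e_v\|_{(q)}+C_qv^{-4}\Bigr)dv .
\end{equation}

It remains to bound $e_\Lambda$. Put $y=\eta\tilde h_\Lambda=G_\Lambda\tilde h_\Lambda\preceq\Lambda^\gamma$. By \eqref{eq:terminal}, $M_\Lambda=b^2y\,\psi(\lambda\eta b^2y^2)$, where $\psi(z)=z^{-1/2}\tanh\sqrt z$ has bounded derivatives of all orders on $[0,\infty)$. The Taylor polynomial of this expression in $\lambda$ is $\widetilde M_\Lambda$. Since $\partial_\lambda^lb^2\preceq\Lambda^{-l\delta}$ and $\eta y^2\preceq\Lambda^{-\eps}$, Taylor's theorem gives $e_\Lambda\preceq\Lambda^{\gamma-(k_*+1)\eps}$. So $\|e_\Lambda\|_{(q)}\le C_q\Lambda^{-3}$, and Gronwall's inequality in \eqref{eq:back} yields
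\[
\|e_s\|_{(q)}\le C_q(\Lambda/s)^2\Lambda^{-3}+C_q\int_s^\Lambda(v/s)^2v^{-4}dv\le C'_qs^{-3},\qquad t\le s\le\Lambda.\qedhere
\]
\end{proof}

We now remove the hypothesis on $\chi_s$ by a continuity argument. To reach the physical value $t=-a$ we use the mean-field differential inequality implied by GHS, an idea that goes back to Newman; see \cite{ABF}.

\begin{proposition}\label{prop:chi}
There is $t_0>2+2\sup_N|a|$ such that
\begin{equation}\label{eq:chi}
\chi_t\le t^{-1}(1+Ct^{-\eps})<2/t,\qquad t_0\le t\le\Lambda .
\end{equation}
For every $c\ge1$ there is $y>0$ such that $0\le M_{-a}(cy)\le y$ for all large $N$. Moreover,
\begin{equation}\label{eq:subg}
\mu_N[e^{\phi(f)}]\le e^{C\|f\|_2^2}\quad\text{for all }f,\qquad\mu_N[\phi(1)^2]\ge1/C .
\end{equation}
\end{proposition}

\begin{proof}
Let $h>0$ be a constant. Expanding the exponential and using Griffiths' inequality,
\[
h\,\mu_{t,0}[\phi(x)\phi(1)]\le\mu_{t,0}[\phi(x)e^{h\phi(1)}]=M_t(h)(x)\,e^{W_t(h)-W_t(0)} .
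\]
Since $W_t$ is convex, this gives
\begin{equation}\label{eq:chiM}
\chi_t\le h^{-1}\|M_t(h)\|_\infty\exp\bigl(h\|M_t(h)\|_\infty\bigr).
\end{equation}
Suppose that $\chi_s\le2/s$ on $[t,\Lambda]$. Proposition~\ref{prop:stab} and \eqref{eq:const} give $M_t(1)=t^{-1}(1+O(t^{-\eps}))$. Then \eqref{eq:chiM} gives the first inequality in \eqref{eq:chi} at $t$, and the second holds if $t_0$ is large. Since $\chi_\Lambda=\eta\|b\|_\infty^2<2/\Lambda$ and $\chi$ is continuous, \eqref{eq:chi} holds on all of $[t_0,\Lambda]$.

Given $c$, let $y=T^\gamma$ and $h_s=(s+a+c)y$ for $-a\le s\le T$. By Proposition~\ref{prop:stab} and \eqref{eq:const},
\[
M_T(h_T)=y\bigl(1-\tfrac\lambda3T^{-\eps}+O_c(T^{-3\eps/2})\bigr)<y
\]
for a large $T$ independent of $N$. The GHS inequality gives $\Delta_PM_s(h_s)\le0$, so \eqref{eq:pol} implies
\[
\frac d{ds}M_s(h_s)\ge\nabla M_s(h_s)\bigl(y-PM_s(h_s)\bigr).
\]
The right side is nonnegative as long as $M_s(h_s)\le y$ at every site. As $s$ decreases from $T$, the inequality $M_s(h_s)\le M_T(h_T)<y$ therefore persists down to $s=-a$. Nonnegativity follows from \eqref{eq:DSS} and $M_{-a}(0)=0$.

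Taking $c=1$ in \eqref{eq:chiM} gives $\chi_{-a}\le C$. This bounds the Hessian of $W_{-a}$ everywhere and proves the first part of \eqref{eq:subg}. For the second, Griffiths' inequality and \eqref{eq:DSS} give $\mu_N[\phi(1)^2]\ge\ip1{\nabla M_{t_0}(0)1}\ge\ip1{M_{t_0}(1)}\ge1/(2t_0)$ if $t_0$ is large.
\end{proof}

\section{Convergence of the Gibbs measures}\label{sec:gibbs}

We compare different values of $N$ by observing the field through white noise. Let $\phi\sim\mu_N$, let $B$ be an independent cylindrical Brownian motion on $L^2(m)$, and put
\[
\omega_\tau=\tau P^{1/2}\phi+B_\tau,\qquad t=\tau-a,\qquad h_t=P^{1/2}\omega_\tau .
\]
The relation $t=\tau-a$ is kept until Section~\ref{sec:finish}. Let $\nu^N_\tau$ and $\mathsf w_\tau$ be the laws of $\omega_\tau$ and $B_\tau$. By the Cameron--Martin formula, the conditional law of the spins given $(\omega_v)_{v\le\tau}$ is $\mu_{t,h_t}$, and
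\[
\ell_N(\omega):=\log\frac{d\nu^N_\tau}{d\mathsf w_\tau}(\omega)=W_t(P^{1/2}\omega)-W_{-a}(0).
\]
Thus $M_t(h_t)$ is a martingale. By L\'evy's characterization,
\begin{equation}\label{eq:innov}
\omega_\tau=g_\tau+\bar B_\tau,\qquad g_\tau=\int_{-a}^tP^{1/2}M_s(h_s)\,ds,
\end{equation}
where $\bar B$ is a cylindrical Brownian motion in the filtration of $\omega$.

\begin{lemma}\label{lem:mod}
For $t_0\le t\le\Lambda$, we have $M_t(h_t)\preceq t^\gamma$ and $g_\tau\preceq t^{1+\gamma}$. In particular $h_t$ is $t$-moderate.
\end{lemma}

\begin{proof}
By \eqref{eq:subg}, $h_{t_0}$ is $t_0$-moderate. Start \eqref{eq:approx} from $h_{t_0}$ and drive it by the increments of $\bar B$. The proof of Proposition~\ref{prop:stab} shows that its drift differs from $PM_s(\tilde h_s)$ by at most $C_qs^{-3}$. Hence
\[
\|h_t-\tilde h_t\|_{(q)}\le\int_{t_0}^t\bigl(\chi_s\|h_s-\tilde h_s\|_{(q)}+C_qs^{-3}\bigr)ds .
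\]
Gronwall's inequality and \eqref{eq:chi} bound the left side by $C_qt$. So $\|M_t(h_t)-M_t(\tilde h_t)\|_{(q)}\le C_q$, while $M_t(\tilde h_t)\preceq t^\gamma$. For $s\le t_0$, the martingale property bounds $M_s(h_s)$. Integration gives the bound on $g_\tau$.
\end{proof}

\begin{proposition}\label{prop:TV}
For every $\tau>0$, the laws $\nu^N_\tau$ converge in total variation to a law $\nu_\tau$. For $\tau\ge2t_0$,
\begin{equation}\label{eq:score}
\limsup_{N,N'\to\infty}\|\nabla\ell_N-\nabla\ell_{N'}\|_{L^2(\nu_\tau\otimes m)}\le C\tau^{-3}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\tau\ge2t_0$, and take all indices large. Let $U_N(\omega)$ be the polynomial of $\mathsf w_\tau$-mean zero with gradient $P^{1/2}\widetilde M_t(P^{1/2}\omega)$. By Lemma~\ref{lem:coeff} and the Gaussian Poincar\'e inequality, $\nabla U_N$ and $U_N$ converge in $L^2$ under $\mathsf w_\tau$. Write $\ell_N=U_N+c_N+R_N$, where $c_N$ is constant and $\mathsf w_\tau[R_N]=0$.

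Take the decomposition \eqref{eq:innov} for an arbitrary second index $N''$. For $0\le z\le1$, the field $P^{1/2}(zg_\tau+\bar B_\tau)$ is $t$-moderate for the model of index $N$. Proposition~\ref{prop:stab} gives
\begin{equation}\label{eq:gradR}
\|\nabla R_N(zg_\tau+\bar B_\tau)\|_{(q)}\le C_q\tau^{-3}.
\end{equation}
At $z=0$, the Poincar\'e inequality gives $\|R_N(\bar B_\tau)\|_{L^2(\mathbb P)}\le C\tau^{-5/2}$. Integrating in $z$ and using $\|g_\tau\|_{(4)}\le C\tau^{3/2}$, we obtain
\begin{equation}\label{eq:R}
\|R_N\|_{L^2(\nu^{N''}_\tau)}\le C/\tau .
\end{equation}

The Gaussian log-Sobolev inequality and Lemma~\ref{lem:mod} give $\nu_\tau^N[\ell_N]\le\frac\tau2\E\|M_t(h_t)\|_2^2\le C_\tau$. So the densities $e^{\ell_N}$ are uniformly integrable. It follows that $U_N-U_{N'}$ and its gradient tend to zero in $\nu^{N''}_\tau$-probability, uniformly in $N''$. By \eqref{eq:Mi} the gradients have bounded fourth moments, so they tend to zero in $L^2(\nu_\tau^{N''}\otimes m)$ as well. Together with \eqref{eq:gradR}, this proves \eqref{eq:score} with $\nu^{N''}_\tau$ in place of $\nu_\tau$, uniformly in $N''$.

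By \eqref{eq:R}, for large $N,N'$ the event $\{|\ell_N-\ell_{N'}-c_N+c_{N'}|\le3\tau^{-1/2}\}$ has probability at least $1-C/\tau$ under both $\nu^N_\tau$ and $\nu^{N'}_\tau$. When $\tau$ is large, comparing these two probabilities gives $|c_N-c_{N'}|\le C\tau^{-1/2}$. Hence
\[
\limsup_{N,N'\to\infty}\|\nu^N_\tau-\nu^{N'}_\tau\|_{\rm TV}\le C\tau^{-1/2}.
\]
For $\tau'<\tau$, the law of $\omega_{\tau'}$ is that of $(\tau'/\tau)\omega_\tau$ plus an independent white noise of variance $\tau'(1-\tau'/\tau)$. This operation does not depend on $N$, so the left side is nondecreasing in $\tau$. It therefore vanishes for every $\tau$. Finally, $\nabla\ell_N-\nabla\ell_{N'}$ is bounded for fixed $N,N'$, so letting $N''\to\infty$ proves \eqref{eq:score}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We have $\nu^N_1[e^{\mathrm i\omega(f)}]=e^{-\|f\|_2^2/2}\mu_N[e^{\mathrm i\phi(P^{1/2}f)}]$. By \eqref{eq:subg}, $\phi(f^N)-\phi(f)\to0$ in $L^2(\mu_N)$ whenever $f^N\to f$ in $L^2(m)$. Hence $\phi$ converges in law to some $\mu$ satisfying \eqref{eq:subg}, and $\nu_\tau$ is the law of $\tau\phi+B_\tau$ with $\phi\sim\mu$. Two approximating sequences for the same $L,\theta,A$ can be interlaced, so they give the same $\mu$.

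By Proposition~\ref{prop:chi} and convexity of $W_{-a}$, for every $c\ge1$ there is $y>0$ with $\log\mu[e^{cy\phi(1)}]\le cy^2$. If the centered variable $\phi(1)$ were Gaussian, its variance would be at most $2/c$ for every $c$. This contradicts \eqref{eq:subg}.
\end{proof}

\begin{lemma}\label{lem:quench}
For fixed $t\in\R$ and bounded $h$, the laws $\mu_{t,h}$ satisfy the hypotheses of Theorem~\ref{thm:main}(iii).
\end{lemma}

\begin{proof}
Suppose that $t\ge-a$; otherwise exchange the two parameters. The two relative entropies between $\mu_N$ and $\mu_{t,0}$ add up to $\frac\tau2\Tr P(\nabla M_{-a}(0)-\nabla M_t(0))$. Conditioning on $\omega_\tau$ and using \eqref{eq:DSS} bounds this by $\frac\tau2\E\|M_t(h_t)\|_2^2\le C_t$. So each measure has uniformly integrable density with respect to the other. Part (i) and \eqref{eq:subg} apply to $\mu_{t,0}$, with $A=-t$. The tilt by $e^{\phi(h)}$ is thus bounded in $L^2(\mu_{t,0})$, and preserves both convergence and uniform integrability.
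\end{proof}

\section{The dynamical $\Phi^4$ limit}\label{sec:dyn}

The Glauber dynamics resample each spin at rate one. Hence the Dirichlet form of the accelerated process is
\[
\mathcal E_N(F)=\eta^{-1}\sum_{x\in V_N}\mu_N\bigl[\Var(F\mid\sigma(y),\,y\ne x)\bigr].
\]
For $G\in\mathcal C$, a flip at $x$ changes $G(\phi)$ by $\pm2b(x)\sqrt{\eta/n}$ times the average of $\nabla G$ over the cell $x$, up to $O(\eta/n)$. The conditional variance is at most a quarter of the squared change. Therefore
\begin{equation}\label{eq:limsup}
\limsup_{N\to\infty}\mathcal E_N(G)\le\mu\bigl[\|\nabla G\|_2^2\bigr].
\end{equation}
The main task is the matching lower bound for arbitrary functions of the spins.

\subsection{A sharp gradient estimate}

For a function $F$ of the spins, let $F^\tau(\omega)=\mu_{t,P^{1/2}\omega}[F]$ be its conditional expectation given $\omega_\tau=\omega$.

\begin{lemma}\label{lem:grad}
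For $t_0\le t\le\Lambda$, we have $\tau\|\nabla F^\tau\|_{L^2(\nu^N_\tau\otimes m)}\le(1+C\tau^{-\eps})\,\mathcal E_N(F)^{1/2}$.
\end{lemma}

\begin{proof}
The function $F_s(h)=\mu_{s,h}[F]$ solves $\partial_sF_s+\frac12\Delta_PF_s+\ip{PM_s}{\nabla F_s}=0$. By \eqref{eq:innov} and It\^o's formula, $\Xi_s=\nabla F_s(h_s)$ satisfies $d\Xi_s=-\nabla M_s\,P\Xi_s\,ds+d(\text{martingale})$. With norms in $L^2(\mathbb P\otimes m)$, Gronwall's inequality and \eqref{eq:chi} give
\[
\|\Xi_t\|\le\exp\Bigl(\int_t^\Lambda\chi_s\,ds\Bigr)\|\Xi_\Lambda\|\le(1+Ct^{-\eps})\frac\Lambda t\|\Xi_\Lambda\| .
\]
Now $\Xi_\Lambda(x)$ is the covariance of $F$ and $\phi(x)$ under the product measure $\mu_{\Lambda,h_\Lambda}$. By Cauchy--Schwarz,
\[
\E\,\Xi_\Lambda(x)^2\le n\eta\,b(x)^2\,\E\Var(F\mid h_\Lambda,\ \sigma(y),\,y\ne x).
\]
Dropping $h_\Lambda$ from the conditioning can only increase the right side. So $\|\Xi_\Lambda\|\le\eta\|b\|_\infty\mathcal E_N(F)^{1/2}$. It remains to use $\|b\|_\infty\le1+C\Lambda^{-\eps}$ and $\nabla F^\tau(\omega_\tau)=P^{1/2}\Xi_t$.
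\end{proof}

\subsection{Convergence of the Dirichlet forms}

For $\rho=\mu$ or $\rho=\nu_\tau$, and $F\in L^2(\rho)$, define
\[
|F|_\rho=\inf\Bigl\{\liminf_j\|\nabla G_j\|_{L^2(\rho\otimes m)}:\ G_j\in\mathcal C,\ G_j\to F\text{ in }L^2(\rho)\Bigr\}.
\]
This functional is convex and lower semicontinuous, hence weakly lower semicontinuous. For uniformly bounded functions $F_N$ of the spins, write $F_N\rightharpoonup F$ if $\mu_N[F_NG]\to\mu[FG]$ for all $G\in\mathcal C$. Every uniformly bounded sequence has such a limit along a subsequence, since the measures $F_N\mu_N$ are dominated by $C\mu_N$.

\begin{proposition}\label{prop:liminf}
If $F_N\rightharpoonup F$, then $|F|_\mu^2\le\liminf_N\mathcal E_N(F_N)$.
\end{proposition}

\begin{proof}
We may assume that $|F_N|\le1$ and $\mathcal E_N(F_N)^{1/2}\to E<\infty$. Fix $\tau\ge2t_0$, and let $F^\tau$ be the conditional expectation of $F(\phi)$ given $\tau\phi+B_\tau$, where $\phi\sim\mu$. For bounded $f$,
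\[
\nu^N_\tau[F_N^\tau e^{\mathrm i\omega(f)}]=e^{-\tau\|f\|_2^2/2}\mu_N[F_Ne^{\mathrm i\tau\phi(P^{1/2}f)}]\longrightarrow\nu_\tau[F^\tau e^{\mathrm i\omega(f)}].
\]
By Proposition~\ref{prop:TV}, $F^\tau_N\to F^\tau$ weakly in $L^2(\nu_\tau)$, and $\ell_N\to\ell:=\log(d\nu_\tau/d\mathsf w_\tau)$ in $\nu_\tau$-probability.

Lemma~\ref{lem:grad} controls gradients under $\nu^N_\tau$, and we use a cutoff to pass to $\nu_\tau$. Choose a smooth $\zeta:\R\to[0,1]$ supported in $[-1/\tau,1/\tau]$, with $\zeta(0)=1$ and $|\zeta'|\le2\tau$. The function $\zeta(\ell_N-\ell_{N'})F^\tau_N$ belongs to $\mathcal C$. Letting $N'\to\infty$ gives
\[
|\zeta(\ell_N-\ell)F^\tau_N|_{\nu_\tau}\le\|\zeta(\ell_N-\ell)\nabla F^\tau_N\|+2\tau\limsup_{N'}\|\nabla\ell_N-\nabla\ell_{N'}\|,
\]
with norms in $L^2(\nu_\tau\otimes m)$. Where the cutoff is nonzero, $e^\ell\le e^{1/\tau}e^{\ell_N}$, so Lemma~\ref{lem:grad} bounds the first term. Estimate \eqref{eq:score} bounds the second. Since $\zeta(\ell_N-\ell)F^\tau_N\to F^\tau$ weakly,
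\[
\tau|F^\tau|_{\nu_\tau}\le(1+C\tau^{-\eps})E+C/\tau .
\]

The map $G\mapsto\bar G(\phi)=\E\,G(\tau\phi+B_\tau)$, averaging over $B$ only, is a contraction from $L^2(\nu_\tau)$ to $L^2(\mu)$. It preserves $\mathcal C$, and Jensen's inequality gives $|\bar G|_\mu\le\tau|G|_{\nu_\tau}$. As $\tau\to\infty$, we have $\overline{F^\tau}\to F$ in $L^2(\mu)$. Indeed, $\mathcal C$ is dense, $G(\phi+B_\tau/\tau)\to G(\phi)$ in $L^2$ for $G\in\mathcal C$, and $F^\tau$ is the best $L^2$ approximation of $F$ by functions of $\tau\phi+B_\tau$. Lower semicontinuity now gives $|F|_\mu\le E$.
\end{proof}

\begin{lemma}\label{lem:closable}
The form $(\mathcal E,\mathcal C)$ is well defined and closable in $L^2(\mu)$.
\end{lemma}

\begin{proof}
We first show that $|\phi(f)|_\mu\ge\|f\|_2$ for bounded $f$. By Gaussian integration by parts,
\[
\Upsilon_N(F):=\E\bigl[F^\tau(\omega_\tau)B_\tau(f)\bigr]=\tau\,\E\ip{\nabla F^\tau(\omega_\tau)}f .
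\]
For $G\in\mathcal C$, apply the second expression to $G$ and the first to $\phi(f)-G$. Lemma~\ref{lem:grad} gives
\[
\Upsilon_N(\phi(f))\le\|f\|_2\Bigl((1+C\tau^{-\eps})\mathcal E_N(G)^{1/2}+\sqrt\tau\,\|\phi(f)-G\|_{L^2(\mu_N)}\Bigr).
\]
The left side equals $\E[\ip f{M_t(h_t)}B_\tau(f)]$. By Lemma~\ref{lem:mod} and Proposition~\ref{prop:stab}, replacing $M_t$ by $\widetilde M_t$ costs $O(\tau^{-5/2})$. Integrating by parts and using \eqref{eq:Mi}, we find
\[
\Upsilon_N(\phi(f))=\tau\ip f{G_tP^{1/2}f}+O(\tau^{-\eps/2}).
\]
Let $N\to\infty$ using \eqref{eq:limsup}, then $G\to\phi(f)$, and finally $\tau\to\infty$. Since $\tau(\tau-A-L)^{-1}f\to f$, the claim follows.

Now suppose that $G_j\in\mathcal C$ tend to $0$ and $\nabla G_j\to\Xi$ in $L^2$. Let $H_j\in\mathcal C$ be truncations of $\phi(f)$ with $H_j\to\phi(f)$ and $\nabla H_j\to f$. For any $G\in\mathcal C$, the functions $H_j+GG_j$ tend to $\phi(f)$ and their gradients tend to $f+G\Xi$. Hence $\mu[\|f+G\Xi\|_2^2]\ge\|f\|_2^2$. Replacing $G$ by small multiples of either sign gives $\mu[G\ip f\Xi]=0$. As $G$ and $f$ are arbitrary, $\Xi=0$.
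\end{proof}

The closure of $\mathcal E$ is therefore $|\cdot|^2_\mu$. By the chain rule it is a conservative Dirichlet form.

\subsection{Finishing the proof}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
Here $t$ denotes the time of the dynamics. Let $\mathcal T^N_t$ and $\mathcal T_t$ be the semigroups of $\mathcal E_N$ and $\mathcal E$.

\emph{Semigroups.} Fix $G\in\mathcal C$ and $\alpha>0$. The resolvent $F_N=\int_0^\infty e^{-\alpha t}\mathcal T^N_tG\,dt$ is uniformly bounded and minimizes $\mathcal E_N(F)+\mu_N[\alpha F^2-2FG]$. By Proposition~\ref{prop:liminf} and \eqref{eq:limsup}, the limiting functional is no larger at any weak limit point of $F_N$ than at any element of the core $\mathcal C$. Hence $F_N\rightharpoonup\int_0^\infty e^{-\alpha t}\mathcal T_tG\,dt$. The spectral measures of $G$ thus have convergent Stieltjes transforms and total masses, so $\mu_N[G\,\mathcal T^N_tG]\to\mu[G\,\mathcal T_tG]$. Polarization gives $\mathcal T^N_tG\rightharpoonup\mathcal T_tG$, and the same limit at time $2t$ gives convergence of the norms.

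\emph{Finite-dimensional distributions.} Say that uniformly bounded $F_N$ converge strongly to $F$ if $\|F_N-G\|_{L^2(\mu_N)}\to\|F-G\|_{L^2(\mu)}$ for all $G\in\mathcal C$. We have shown that $\mathcal T^N_tG\to\mathcal T_tG$ strongly. By density of $\mathcal C$ and contractivity, strong convergence is preserved by the semigroups and by multiplication by elements of $\mathcal C$. So $F_N=\mathcal T^N_{t_1}(G_1\mathcal T^N_{t_2}(G_2\cdots))$ converges strongly to the corresponding expression $F$.

Let $\rho_N$ be the initial densities and $\mu_0$ the limiting initial law. For each $\kappa>0$, uniform integrability provides $C_\kappa$ such that $\mu_N[\rho_NH]\le C_\kappa\mu_N[H]+\kappa$ whenever $0\le H\le1$. This inequality passes to the limit, so $\mu_0\ll\mu$. Approximating $F$ boundedly by $G\in\mathcal C$ and applying it to $|F_N-G|$ gives $\mu_N[\rho_NF_N]\to\mu_0[F]$. By \eqref{eq:subg}, replacing a test function $f$ by $f^N/b$ does not change the limit.

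\emph{Tightness.} By uniform integrability it suffices to treat the stationary process. Let $Y_t=\X^N_t(f^N)$ for $0\le t\le T$. Let $Z$ and $\hat Z$ be the Dynkin martingales of $Y$ and of its time reversal. By reversibility the drifts cancel, as in \cite{LZ}:
\[
Y_t-Y_0=\tfrac12\bigl(Z_t+\hat Z_{T-t}-\hat Z_T\bigr)
\]
away from jump times. Both martingales have jumps at most $2\|f^N\|_\infty/(n\sqrt\eta)\to0$, and their predictable brackets grow at rate at most $4\lambda\|f^N\|_\infty^2$. They are therefore tight with continuous limits \cite[Theorem~VI.4.13]{JS}, and so is $Y$. The limit is a continuous Markov process with semigroup $\mathcal T_t$.
\end{proof}

\section{Lattice equations and initial profiles}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
We use the block construction of Simon and Griffiths \cite{SG}. Fix $N$, split each cell into $k$ equal parts, keep the kernels $p^N_t$, and take $\eta=(\theta/nk)^{1/2}$ and $a=A$. The new model has $nk$ sites and satisfies (H1) with the same constant. By symmetry, its counterterm $r$ is constant on each original cell.

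Since $p^N_\eta\le n$, Proposition~\ref{prop:pert} gives $\|D^l_t\|_\infty\preceq nt^{-2}$, and hence $[\Theta^l_t]_0\preceq nt^{-2}$. By \eqref{eq:counter}, $r$ stays bounded as $k\to\infty$. Let $\bar r_N$ be its limit along a subsequence. For $d<2$ it is zero, and for $2\le d<3$ the stated formula follows from \eqref{eq:wick}.

The averages $Y(x)$ of $\eta^{-1/2}\sigma_{t/\eta}$ over the original cells form a Markov chain with jumps of size $2/(k\sqrt\eta)\to0$. Locally uniformly in $Y$, its drift satisfies
\[
\eta^{-3/2}\Bigl[\tanh\bigl(\sqrt\eta\,\beta bP^N_\eta(bY)\bigr)-\sqrt\eta\,Y+O(1/k)\Bigr]\longrightarrow L_NY+(A+\bar r_N)Y-\tfrac13Y^3 .
\]
The covariance rate is diagonal, with entries $(2+o(1))/(k\eta^2)\to2n/\theta$. The stationary laws are tight by \eqref{eq:subg}. Equation \eqref{eq:lattice} is a nondegenerate finite-dimensional gradient diffusion with a confining quartic potential, so it is well posed and has a unique invariant law. By diffusion approximation \cite[Theorem~7.4.1]{EK}, the stationary chain converges to the stationary solution $\Phi^N$.

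Choose $k=k_N$ so large that the two path laws are within Prokhorov distance $1/N$, using the supremum norm on $\R^{V_N}$. The resulting sequence of spin models satisfies (H1), (H2) and \eqref{eq:scaling}. By Theorem~\ref{thm:main} it converges to $\Phi$, and hence so does $\Phi^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Here $\delta>1$, $b=1$, $\eps=1/2$ and $\gamma=1/4$.

\emph{Dependence on the initial configuration.} Fix $\sigma_0,\sigma'_0$, and run both chains with the same clocks and uniform variables, in unscaled time $u$. Let $\Delta_u=\sigma_u-\sigma'_u$, and let $I_u$ be the indicator of the sites not yet updated. Let $P'$ be $P$ with its diagonal removed. Put
\[
Z_u=\|(1-I_u)\Delta_u\|_1,\qquad\varrho_u=\|P'(I_u\Delta_0)\|_1 .
\]
An update at $x$ produces a difference of mean modulus at most $\beta|P'\Delta_u(x)|$. So the drift of $Z$ is at most $(\beta-1)Z_u+\beta\varrho_u$. The variables $I_u(x)$ are independent with mean $e^{-u}$, and $p^N_\eta/n\le C\eta^\delta$. Computing the mean and variance of $P'(I_u\Delta_0)$ gives
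\[
\E\varrho_u\le e^{-u}\|P\Delta_0\|_1+Ce^{-u/2}\eta^{\delta/2}.
\]
Optional stopping of the supermartingale $e^{-|a|\eta u}Z_u-\beta\int_0^u\varrho$ yields
\[
\mathbb P\Bigl(\sup_{u\le T/\eta}Z_u>z\Bigr)\le C_Tz^{-1}\bigl(\|P\Delta_0\|_1+\eta^{\delta/2}\bigr).
\]
For $\|f\|_\infty\le1$, the remaining contribution $Y_u=\ip{I_u\Delta_0}{Pf}$ solves $dY=-Y\,du+d(\text{martingale})$, where the martingale has total variance at most $4/n$. Hence $\E\sup_u|Y_u|\le\|P\Delta_0\|_1+C\eta$. Altogether,
\begin{equation}\label{eq:couple}
\mathbb P\Bigl(\sup_{t\le T}\eta^{-1/2}|\ip{\Delta_{t/\eta}}{Pf}|>z\Bigr)\le\frac{C_T}z\Bigl(\eta^{-1/2}\|P\Delta_0\|_1+\eta^{(\delta-1)/2}\Bigr).
\end{equation}

\emph{Approximation of the profile.} Let $g$ be bounded, let $s$ be large and fixed, and sample $\sigma'_0$ from $\mu_{s,h}$ with $h=s\sqrt\theta\,g$. By Proposition~\ref{prop:stab} and \eqref{eq:Mi}, the mean of $\phi$ is $\sqrt\theta\,sG_sg+O(s^{-1/8})$.

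Griffiths' third inequality \cite{Gri} states that $\langle\sigma_x\sigma_y\rangle\le\sum_zJ_{xz}\langle\sigma_z\sigma_y\rangle$ for $x\ne y$, in any zero-field ferromagnet with couplings $J_{xz}$. Iterating it gives $\nabla M_s(0)\le G_s$ entrywise. By \eqref{eq:DSS} and (H1), the total variance of $P\phi$ is thus at most $\Tr(PG_sP)\le Cs^{1-\delta}$. Therefore
\[
\lim_{s\to\infty}\limsup_{N\to\infty}\E\|\eta^{-1/2}P\sigma'_0-g\|_1=0 .
\]

By Lemma~\ref{lem:quench} and Theorem~\ref{thm:main}, the dynamics started from $\sigma'_0$ converge to a continuous process. Choose $g$ close to $\Phi_0$ in $L^1$, and then $s$ large. By \eqref{eq:couple}, the laws of $(\X^N(Pf_i^N))_{i\le k}$ are eventually within any given Prokhorov distance of a convergent sequence. They therefore converge. The limit is the limit of these continuous processes as $s\to\infty$ and $g\to\Phi_0$, and it depends on the initial configurations only through $\Phi_0$.
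\end{proof}

\end{document}
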